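\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\Ss}{\mathcal S}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}
\newcommand{\ba}{\mathbf a}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ld}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\nb}{\nabla}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\DeclareMathOperator{\re}{Re}
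\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Almost sure GWP of the energy-critical NLS on $\R^3$]
{Almost sure global well-posedness and scattering of the energy-critical nonlinear Schr\"odinger equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing quintic nonlinear Schr\"odinger equation on $\R^3$, with initial data given by the Wiener randomization of a function in $H^s(\R^3)$. For $s<1$ close to $1$, we prove that almost surely there is a unique global solution and that it scatters. No symmetry, decay, or smallness is assumed. We treat the equation as a perturbed energy-critical equation. The required energy bound comes from an $\eps$-regularity criterion with polynomial constants and a decomposition of the random linear solution into beams.
\end{abstract}

\maketitle
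\tableofcontents

\section{Introduction}

\subsection{Nonlinear Schr\"odinger equation with random data}
We study the defocusing quintic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\dt u+\Delta u=\NN(u):=|u|^4u,\qquad (t,x)\in\R\times\R^3,
\end{equation}
with random initial data of infinite energy. Fix $\psi\in C_c^\infty(\R^3)$ with $\sum_{k\in\Z^3}\psi(\xi-k)=1$. Let $\{g_k\}_{k\in\Z^3}$ be independent mean-zero complex random variables with $\sup_k\mathbb E|g_k|^q<\infty$ for every $q<\infty$, for example standard Gaussians or random signs. The \emph{Wiener randomization} \cite{ZF12,LM14,BOP15} of $f\in H^s(\R^3)$ is
\begin{equation}\label{rand}
f^\omega=\sum_{k\in\Z^3}g_k(\omega)\,\psi(-i\nb-k)f .
\end{equation}

Both \eqref{NLS} and its conserved energy
\[
E(u)=\frac12\int_{\R^3}|\nb u|^2dx+\frac16\int_{\R^3}|u|^6dx
\]
are invariant under the dilation
\begin{equation}\label{scale}
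u(t,x)\longmapsto \rho^{1/2}u(\rho^2t,\rho x).
\end{equation}
The critical regularity is therefore $s=1$. Finite-energy solutions are global and scatter, by Bourgain \cite{Bo99} in the radial case and Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT08} in general. For $s<1$ the equation is ill-posed \cite{CCT03}, and \eqref{rand} does not in general improve the Sobolev regularity of $f$.

B\'enyi--Oh--Pocovnicu \cite{BOP15}, for the cubic equation, and Brereton \cite{Bre19}, for the quintic equation, constructed local solutions with data \eqref{rand} below the critical regularity. Their large-data global results are conditional on an a priori bound for the nonlinear part of the solution. For the energy-critical NLS, Oh--Okamoto--Pocovnicu \cite{OOP19} obtained almost sure global existence in dimensions five and six. In dimension four, almost sure scattering was proved for radial $f$ by Killip--Murphy--Vi\c san \cite{KMV19} and Dodson--L\"uhrmann--Mendelson \cite{DLM19}. Spitz \cite{Sp21} treated non-radial $f$ after additional randomizations in angle and in physical space.

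The closest result in dimension three is due to Shen--Soffer--Wu \cite{SSW21}. They prove almost sure scattering for every $s\in\R$, but for a different randomization, in which the unit cubes at frequency $N$ are replaced by cubes of side $N^{-a}$ with $a>10$. The linear solution then has two derivatives in $L^2_tL^\infty_x$, and their energy estimate uses this smoothing. It is not available for \eqref{rand}. As far as we know, almost sure global existence for \eqref{NLS} with large data \eqref{rand} was not known for any $s<1$, even for radial $f$.

\subsection{Main result}
Let $S(t)=e^{it\Delta}$. By a solution with data $u_0$ we mean a solution of
\[
u(t)=S(t)u_0-i\int_0^tS(t-t')\NN(u)(t')\,dt'.
\]

\begin{theorem}\label{Th}
There exists $s_0<1$ with the following property. Let $s>s_0$ and $f\in H^s(\R^3)$. Then, almost surely, \eqref{NLS} with $u(0)=f^\omega$ has a global solution in the class
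\[
S(t)f^\omega+C(\R;H^1(\R^3)),
\]
and it is unique in this class. There exist $w_\pm\in H^1(\R^3)$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-S(t)(f^\omega+w_\pm)\|_{H^1}=0 .
\]
Moreover, the smooth solutions with data $P_{\le n}f^\omega$ converge to $u$ in $L^\infty(\R;L^2(\R^3))$ as the dyadic number $n$ tends to infinity.
\end{theorem}

We follow the strategy by which Li--Okamoto--Tao \cite{LOT24}, building on \cite{BOP15}, solved the stochastic quintic NLS on $\mathbb T^3$. One subtracts the random linear solution, measures it in Lebesgue norms with large exponents, and views the equation for the remainder as a perturbation of \eqref{NLS}. An a priori energy bound then allows one to iterate a perturbation lemma. In \cite{LOT24} the random term belongs to $H^1$, and the energy bound follows from It\^o's formula. Here the energy is infinite, and proving this bound takes up most of the paper.

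Let $z_N=S(t)P_Nf^\omega$ and $w=u-S(t)f^\omega$. The energy that $w$ draws from $z_N$ is at most $|\langle w,\Delta z_N\rangle|$, which is trivially of size $N^{1-s}A$ when $\|w\|_{H^1}\le A$. By the high-low method \cite{Bo98,CO12}, used as in \cite{SSW21}, it suffices to gain a power of $N$ with a loss that is \emph{polynomial} in $A$. The space-time bounds of \cite{CKSTT08} grow too fast for this purpose. We use two other ingredients.

The first is an $\eps$-regularity criterion (Proposition \ref{Prop:reg}). It confines the points where $u$ concentrates to a space-time region of diameter $A^C$, and to $A^C$ balls of radius $R$ during each time interval of length $R^2$. In particular, a concentrating bubble cannot travel with a fast wave packet of $z_N$. The induction on scales is in the spirit of \cite{CKN82}. It combines the decay of waves emitted in the distant past \cite{Bo99,Ta05} with almost conservation of mass and the interaction Morawetz inequality \cite{CKSTT04,CKSTT08}. As in \cite{SSW21}, the derivative in the Morawetz error is moved to the linear part.

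On a bounded region, local smoothing gains $N^{-1/2}$; in the random setting it was used in \cite{DLM19}. In three dimensions this only recovers the trivial bound. The second ingredient (Proposition \ref{Prop:beam}) splits $z_N$ into thin beams. The beams that meet the concentration set carry little mass, and we pair them with $w$ directly. The other beams only see a region where the equation is perturbative. A different wave packet argument for the wave equation appears in \cite{Bri21}.

\begin{remark}
The number $s_0$ is an absolute constant, but the proof places it very close to $1$, because the powers of $A$ are large. We obtain no information for smaller $s$.
\end{remark}

Section \ref{SEC:pre} collects the linear, Morawetz, and probabilistic estimates. Section \ref{SEC:pert} studies the perturbed equation, and Section \ref{SEC:Th} proves the energy bound and Theorem \ref{Th}.

\section{Preliminary results and function spaces}\label{SEC:pre}

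We write $B(x,\rho)$ for a ball in $\R^3$ and $B(\rho)=B(0,\rho)$. A \emph{unit cube} is a translate of $[0,1]^4$ in space-time. A \emph{free solution} is a solution of $(i\dt+\Delta)u=0$. Fix a radial $\phi\in C_c^\infty(B(2))$ with $0\le\phi\le1$ and $\phi=1$ on $B(1)$. For $M>0$, let $P_{\le M}$ have symbol $\phi(\xi/M)$. Set $P_1=P_{\le1}$, and $P_M=P_{\le M}-P_{\le M/2}$ for dyadic $M\ge2$. We also write
\[
\DD_{t_0}G(t)=-i\int_{t_0}^tS(t-t')G(t')dt',\qquad
\delta_hG=G(\cdot+h)-G,\qquad
[G]=\sup_{h\ne0}\frac{\|\delta_hG\|_{L^3}}{|h|^{1/2}} .
\]
Interpolation between $L^2$ and $L^6$ gives $[G]\les\|\nb G\|_{L^2}$. In mixed norms the time variable comes first.

\subsection{Linear and Strichartz estimates}
Let $\|u\|_{\Ss}=\|u\|_{L^\infty L^2}+\|u\|_{L^2L^6}$ and $\|u\|_{\Ss^b}=\|\langle\nb\rangle^bu\|_\Ss$. The norm $\Ss$ controls $L^qL^r$ whenever $\frac2q+\frac3r=\frac32$ and $q\ge2$. The Strichartz estimates \cite{KT98} give
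\begin{equation}\label{Str}
\|u\|_{\Ss}\les\|u(t_0)\|_{L^2}+\|(i\dt+\Delta)u\|_{L^1L^2+L^2L^{6/5}+L^{20/11}L^{5/4}} .
\end{equation}
Together with Bernstein's inequality, this yields
\begin{equation}\label{StrL1}
\|P_{\le K}\DD_{t_0}G\|_{\Ss}\les K^{1/2}\|G\|_{L^2L^1}.
\end{equation}
We use the local smoothing estimate \cite{CS88,KPV93} in the form
\begin{equation}\label{LS}
\|\langle x\rangle^{-4}S(t)h\|_{L^2(\R\times\R^3)}\les\|h\|_{\dot H^{-1/2}}.
\end{equation}
By non-stationary phase, for every $j$,
\begin{equation}\label{speed}
\text{the kernel of }P_{\le K}S(t)\text{ is }O_j\big(K^3(K|x|)^{-j}\big)\text{ for }|x|\ge10K|t|.
\end{equation}

\begin{lemma}\label{Lem:disp}
We have $\|\delta_h\NN(u)\|_{L^1}\les|h|^{1/2}\|u\|_{L^6}^4[u]$ and
\[
\|S(t)P_{\le M}\NN(u)\|_{L^\infty}\les\min(M^{5/2},|t|^{-5/4})\|u\|_{L^6}^4[u].
\]
\end{lemma}

\begin{proof}
The first bound is H\"older's inequality. It shows that the homogeneous Littlewood--Paley piece of $\NN(u)$ at frequency $M'$ has $L^1$ norm $\les M'^{-1/2}\|u\|_{L^6}^4[u]$. On this piece, $S(t)$ maps $L^1$ to $L^\infty$ with norm $\les\min(M'^3,|t|^{-3/2})$. Now sum over $M'\les M$.
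\end{proof}

We also need a critical norm with less than one derivative, as in Kato \cite{Ka94}. Set
\[
X^b(I)=L^{40}(I;B^b_{5,5}(\R^3)),\qquad X=X^{3/20}.
\]
Sobolev embedding gives $\Ss^1\subset X\subset L^{40}L^{20/3}$ and $X^{1/2}\subset L^{40}L^{30}$.

\begin{lemma}\label{Lem:non}
Let $J\subset[t_0,\infty)$ be an interval. For $b\in\{\frac3{20},\frac12\}$,
\begin{equation}\label{nonX}
\big\|\DD_{t_0}\big(\ind_J(\NN(u)-\NN(u'))\big)\big\|_{X^b([t_0,\infty))}
\les\big(\|u\|_{X^b(J)}+\|u'\|_{X^b(J)}\big)^4\|u-u'\|_{X^b(J)}.
\end{equation}
For $0\le b\le1$, on any time interval,
\begin{equation}\label{nonS}
\||u|^4d\|_{L^{20/11}L^{5/4}}\les\|u\|_X^4\|d\|_\Ss,\qquad
\|\NN(u)\|_{L^{20/11}W^{b,5/4}}\les\|u\|_X^4\|u\|_{\Ss^b}.
\end{equation}
\end{lemma}

\begin{proof}
The operator $S(t)$ maps $B^b_{5/4,5}$ to $B^b_{5,5}$ with norm $\les|t|^{-9/10}$. By the Hardy--Littlewood--Sobolev inequality, $\DD_{t_0}$ maps $L^8B^b_{5/4,5}$ to $X^b$. The description of Besov norms by differences and H\"older's inequality give
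\[
\|u_1\cdots u_5\|_{B^b_{5/4,5}}\les\sum_i\|u_i\|_{B^b_{5,5}}\prod_{j\ne i}\|u_j\|_{L^{20/3}},
\]
and \eqref{nonX} follows. For \eqref{nonS}, use H\"older's inequality and the fractional Leibniz rule with the admissible pair $(\frac{20}9,5)$.
\end{proof}

\subsection{Interaction Morawetz inequality}
We record the computation of \cite{CKSTT04,CKSTT08} with a general source term. Write $\{G,g\}=\re(G\nb\bar g-g\nb\bar G)$.

\begin{lemma}\label{Lem:Mor}
Let $g$ be smooth and compactly supported in $x$, and let $(i\dt+\Delta)g=G$ on an interval $J$. Put
\[
\ba(t,x)=\int\frac{x-x'}{|x-x'|}|g(t,x')|^2dx',\qquad m=\sup_{J}\|g\|_{L^2}^2,\qquad \mathcal T=\int_J\!\int|\im(\bar gG)|\,dxdt .
\]
Then $|\ba|\le m$, $\dv\ba\ge0$, $|\nb\ba|\les m^{1/2}\|\nb g\|_{L^2}$, and
\[
8\pi\int_J\|g\|_{L^4}^4dt+2\int_J\!\int\ba\cdot\{G,g\}\,dxdt\le4m^{1/2}(m+\mathcal T)\sup_J\|\nb g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
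The bound on $\nb\ba$ follows from Hardy's inequality. With $\varrho=|g|^2$ and $p=2\im(\bar g\nb g)$, we have
\[
\dt\varrho+\dv p=2\im(\bar gG),\qquad
\dt p_j=\partial_j\Delta\varrho-4\partial_k\re(\partial_j\bar g\,\partial_kg)+2\{G,g\}_j .
\]
Differentiate $\int\ba\cdot p\,dx$ in time. Since $-\Delta\Delta|x|=8\pi\delta$, the term with $\Delta\varrho$ gives $8\pi\|g\|_{L^4}^4$. Let $H_{jk}$ be the Hessian of $|x|$ evaluated at $x-x'$. The terms
\[
\iint H_{jk}\big(4\varrho(x')\re(\partial_j\bar g\,\partial_kg)(x)-p_j(x)p_k(x')\big)dxdx'
\]
are nonnegative, by symmetrization and the Cauchy--Schwarz inequality. The remaining terms are $2\int\ba\cdot\{G,g\}$ and a term bounded by $2\|p\|_{L^1}\|\im(\bar gG)\|_{L^1}$. Integrate in time and use $\|p\|_{L^1}\le2m^{1/2}\|\nb g\|_{L^2}$.
\end{proof}

\subsection{Regularity of the random linear solution}
For dyadic $N\ge1$, define
\[
\|Y\|_{\ZZ_N}=\|Y\|_{L^\infty(\R;L^2\cap L^\infty)}+\|Y\|_{L^2(\R;L^6\cap L^\infty)}+N^{1/2}\sup_Q\|Y\|_{L^2L^\infty(Q)},
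\]
where $Q$ ranges over unit cubes. This norm is translation invariant.

\begin{lemma}\label{Lem:rand}
Let $\kappa\ge1$. Suppose that each $h_k\in L^2$ is deterministic, with Fourier support contained both in some ball of radius $\kappa$ and in $\{N/4\le|\xi|\le4N\}$ \textup(in $B(4)$ if $N=1$\textup). Then, for $10\le q<\infty$,
\[
\Big\|\,\big\|\sum_kg_kS(t)h_k\big\|_{\ZZ_N}\Big\|_{L^q(\Omega)}\les_qN^{5/q}\kappa^{3/2}\Big(\sum_k\|h_k\|_{L^2}^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $Y_k=S(t)h_k$ and $Y=\sum g_kY_k$. If $\|\cdot\|$ is a mixed Lebesgue norm with exponents in $[2,q]$, the inequalities of Khintchine and Minkowski give
\begin{equation}\label{Kh}
\big\|\|Y\|\big\|_{L^q(\Omega)}\les_q\Big(\sum_k\|Y_k\|^2\Big)^{1/2}.
\end{equation}
Apply this to $L^2_x$ at $t=0$, to $L^2L^6$, to $L^2L^q$, and to $L^qL^q$. By the Strichartz and Bernstein inequalities, each of these norms of $Y_k$ is $\les\kappa^{3/2}\|h_k\|_{L^2}$. Bernstein's inequality in space and in space-time gives $\|Y\|_{L^2L^\infty}\les N^{3/q}\|Y\|_{L^2L^q}$ and $\|Y\|_{L^\infty L^\infty}\les N^{5/q}\|Y\|_{L^qL^q}$. This treats the first two norms.

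For the third, it suffices to consider lattice cubes $Q$. Let $I_Q$ be the time interval of $Q$, let $x_Q$ be its spatial center, and put $\omega_Q=\langle x-x_Q\rangle^{-4}$. Convolution with rapidly decaying reproducing kernels gives
\[
\|Y\|_{L^2L^\infty(Q)}\les N^{3/q}\|\omega_QY\|_{L^2(I_Q;L^q)},\qquad
\|\omega_QY_k\|_{L^2(I_Q;L^q)}\les\kappa^{3/2}n_{k,Q},
\]
where $n_{k,Q}=\|\omega_QY_k\|_{L^2(I_Q\times\R^3)}$. We have $n_{k,Q}\les N^{-1/2}\|h_k\|_{L^2}$, by \eqref{LS} if $N>1$ and trivially if $N=1$. Also $\|n_{k,Q}\|_{\ell^{10/3}_Q}\les\|Y_k\|_{L^{10/3}_{t,x}}\les\|h_k\|_{L^2}$. Hence $\|n_{k,Q}\|_{\ell^q_Q}\les N^{-\frac12+\frac5{3q}}\|h_k\|_{L^2}$. Bound the supremum over $Q$ by the $\ell^q$ norm, and apply \eqref{Kh} and Minkowski's inequality.
\end{proof}

Fix $\sigma<s$ and let $z_N=S(t)P_Nf^\omega$. Take $q$ large in Lemma \ref{Lem:rand} and sum the expectations over $N$. This shows that almost surely there is $\Lambda<\infty$ such that
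\begin{equation}\label{zN}
\|z_N\|_{\ZZ_N}+N^{-1}\|\nb z_N\|_{\ZZ_N}\le\Lambda N^{-\sigma}\quad\text{for all dyadic }N\ge1 .
\end{equation}
If $\sigma>\frac12$, interpolation gives $\sum_N\|z_N\|_{X^{1/2}(\R)}<\infty$.

Set $\alpha=10^{-5}$, and let $R=R_N$ be the largest dyadic number not exceeding $N^{-\alpha}$. In the next statement the exceptional null set does not depend on $\Sigma$. This matters because $\Sigma$ will depend on the nonlinear solution.

\begin{proposition}\label{Prop:beam}
Almost surely there is $\Lambda<\infty$ such that the following holds for all large dyadic $N$. Let $m\ge1$, $1\le D\le R^{-1/2}$, and $\Sigma\subset[-D,D]\times B(D)$. Suppose that, for each interval $J$ of length $R^2$, the spatial projection of $\Sigma\cap(J\times\R^3)$ is covered by $m$ balls of radius $R$. Then $N^{-2}\Delta z_N=Z^\sharp+Z^\flat$, where $Z^\sharp$ and $Z^\flat$ are free solutions with Fourier support in $\{N/4\le|\xi|\le4N\}$, and
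\begin{equation}\label{beam}
\|Z^\sharp\|_{L^\infty L^2}\les\Lambda m^{1/2}D^2RN^{-\sigma},\qquad
\|Z^\flat\|_{\ZZ_N}\les\Lambda R^{-21}N^{-\sigma},\qquad
\sup_\Sigma|Z^\flat|\les\Lambda N^{-10}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: the beams.}
Use a smooth angular partition of unity in frequency to write $N^{-2}\Delta z_N=\sum_aZ_a$. There are $O(R^{-4})$ pieces, with boundedly overlapping Fourier supports, and $Z_a$ has frequencies within angle $R^2$ of a unit vector $e_a$. For each $a$, use coordinates $x=(x_1,x')$ with $x_1=x\cdot e_a$, and let $G_a(t,x')=Z_a(t,0,x')$.

For $G(t,x')$ with Fourier support in $\Gamma=\{N^2/5\le-\tau\le5N^2,\ |\xi'|\le3R^2N\}$, define
\[
\mathcal E_aG(t,x)=(2\pi)^{-3}\int e^{i(t\tau+x'\cdot\xi'+x_1\sqrt{-\tau-|\xi'|^2})}\,\widehat G(\tau,\xi')\,d\tau d\xi' .
\]
This is a free solution with frequencies in $\{N/4\le|\xi|\le4N\}$, within angle $O(R^2)$ of $e_a$. The change of variables $\tau=-|\xi|^2$ shows that
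\begin{equation}\label{trace}
\mathcal E_aG_a=Z_a,\qquad\|\mathcal E_aG(t)\|_{L^2(\R^3)}\sim N^{1/2}\|G\|_{L^2_{t,x'}}.
\end{equation}

Fix a Schwartz function on $\R\times\R^2$ with integral one and Fourier support in the unit ball. Let $\varphi$ be its $L^1$-normalized dilate to scale $R^3$. Tile the region $|t|,|x'|\les R^{-1}$ by $O(R^{-12})$ cubes $c$ of side $R^3$, and set
\[
Z_{a,c}=\mathcal E_a\big((\ind_c*\varphi)G_a\big).
\]
Multiplication by $\ind_c*\varphi$ is bounded on $L^2$ and moves $(\tau,\xi')$ by at most $R^{-3}$. Hence $Z_{a,c}$ is a random series as in Lemma \ref{Lem:rand}, with $\kappa\sim R^{-3}$. Summing expectations over $a$, $c$, and $N$, we find that almost surely
\begin{equation}\label{pieces}
\sum_a\|Z_a\|_{\ZZ_N}^2\le\Lambda^2N^{-2\sigma},\qquad
\sum_{a,c}\|Z_{a,c}\|_{\ZZ_N}\le\Lambda R^{-21}N^{-\sigma}
\end{equation}
for all large $N$. The rest of the proof is deterministic.

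\textbf{Step 2: selection.}
Let $E_a$ be the union of the cubes $c$ that meet one of the boxes
\begin{equation}\label{box}
\{|t-t_*|\le R^2,\ |x'-x_*'|\le R\},\qquad(t_*,x_*)\in\Sigma .
\end{equation}
Put $\Phi_a=\ind_{E_a}*\varphi$ and
\[
Z^\sharp=\sum_a\mathcal E_a(\Phi_aG_a),\qquad Z^\flat=\sum_a\mathcal E_a((1-\Phi_a)G_a).
\]
The second bound in \eqref{beam} follows from \eqref{pieces}.

We have $|\Phi_a|\les1$. Moreover, $|\Phi_a|\les N^{-100}$ outside a set contained in $|t|+|x'|\les D$ whose time slices have area $O(mR^2)$. By almost orthogonality in $a$ and \eqref{trace},
\[
\|Z^\sharp(t)\|_{L^2}^2\les N\sum_a\|\Phi_aG_a\|_{L^2}^2
\les\sum_a\Big(NmR^2\int_{|t|\les D}\|Z_a\|_{L^\infty(B(CD))}^2dt+N^{-100}\|Z_a\|^2_{\ZZ_N}\Big).
\]
The integral is $\les D^4N^{-1}\|Z_a\|_{\ZZ_N}^2$. This gives the first bound.

For the third bound, write $\mathcal E_aG(\cdot,x_1,\cdot)=K_{x_1}*G$. Here $\widehat K_{x_1}$ is $e^{ix_1\sqrt{-\tau-|\xi'|^2}}$ times a smooth cutoff adapted to $\Gamma$. Since $R^4N\ge1$, for $|x_1|\le D$ we have
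\[
|\partial_\tau^j\partial_{\xi'}^\beta\widehat K_{x_1}|\les_{j,\beta}(D/N)^j(DR^2)^{|\beta|}.
\]
Therefore $|K_{x_1}|\les_jN^4\langle Nt/D\rangle^{-j}\langle x'/(DR^2)\rangle^{-j}$ for every $j$. Now $D/N$ is smaller than $R^2$, and $DR^2$ is smaller than $R$, by a power of $N$. So $K_{x_1}$ has $L^1$ norm $O(N^{-100})$ outside $\{|t|\le R^2/2,\ |x'|\le R/2\}$, and its total $L^1$ norm is $O(N^4)$. On the concentric half of each box \eqref{box} we have $1-\Phi_a=O(N^{-100})$. Since $\|G_a\|_{L^\infty}\le\Lambda$, the third bound follows.
\end{proof}

\section{Energy-critical NLS with a perturbation}\label{SEC:pert}

Let $u\in C(I;H^\infty)$ solve \eqref{NLS} on $I=[t_{\rm in},T]$, and let $z\in C(\R;H^\infty)$ be a free solution. Then $v=u-z$ solves the perturbed equation
\[
i\dt v+\Delta v=\NN(v+z).
\]
We assume that, for some $A\ge2$,
\begin{equation}\label{hypA}
\sup_{t\in I}\|\nb v(t)\|_{L^2}\le A,\qquad\sup_{t\in\R}\big(\|z(t)\|_{L^6}+[z(t)]\big)\le A .
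\end{equation}
These conditions are invariant under \eqref{scale}. They do not involve the energy of $z$.

\subsection{An $\eps$-regularity criterion}

\begin{definition}
Let $0<\ld<1$ and let $R_0$ be dyadic. A point $(t,x)\in I\times\R^3$ is \emph{$(\ld,R_0)$-regular} if
\[
\rho^{1/2}|P_{\le1/\rho}v(t,x)|\le\ld^{1/2}\quad\text{for all dyadic }\rho\le R_0 .
\]
\end{definition}

Let $(\nb v)^*$ be the Hardy--Littlewood maximal function of $|\nb v|$ in $x$. Then $|v-P_{\le1/\rho}v|\les\rho(\nb v)^*$. Optimizing over $\rho\le R_0$, as in Hedberg \cite{He72}, we obtain at every $(\ld,R_0)$-regular point
\begin{equation}\label{Hed}
|v|\les\ld^{1/2}R_0^{-1/2}+v_\ld,\qquad\text{where}\quad v_\ld=(\ld(\nb v)^*)^{1/3},\quad\|v_\ld\|_{L^\infty L^6}\les(\ld A)^{1/3}.
\end{equation}

\begin{proposition}\label{Prop:reg}
There is an absolute constant $C_0\ge100$ with the following property. Assume \eqref{hypA}. Let $0<\ld\le A^{-C_0}$, let $R_0$ be dyadic, and let $(t_*,x_*)\in I\times\R^3$. Put
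\[
\RR=\ld^{-20}R_0,\qquad Q_*=[t_*-\RR^2,t_*+\RR^2]\times B(x_*,\RR),\qquad\ell=S(t-t_{\rm in})v(t_{\rm in}).
\]
Suppose that
\begin{enumerate}
\item[(a)] $(1+\RR)^{5/4}\|z\|_{L^\infty C^{3/4}}\le\ld^{40}$,
\item[(b)] $\|\ell\|_{L^{10}(Q_*)}\le\ld$,
\item[(c)] $\|\ind_{[t_{\rm in},t_*]}\NN(u)\|_{L^2L^1(Q_*)}\le\ld R_0^{3/2}$.
\end{enumerate}
Then $(t_*,x_*)$ is $(\ld,R_0)$-regular.
\end{proposition}

\begin{proof}
We may assume $(t_*,x_*)=(0,0)$. Set $F=\ind_I\NN(u)$, and extend $v$ by $\ell$ for $t<t_{\rm in}$. Then
\begin{equation}\label{Duh}
v(t)=\ell(t)-i\int_{-\infty}^tS(t-t')F(t')dt',\qquad t\le0 .
\end{equation}
We use the parameters
\[
L=\ld^{-10},\qquad K=\ld^{-3/4},\qquad\tau=\ld^{1/4},\qquad Y=\ld^{5/8},
\]
and a dyadic number $r\sim\ld^{1/24}$. In this proof, $a\lea b$ means $a\le C(A\log\frac1\ld)^Cb$ with an absolute constant $C$. If $C_0$ is large, this factor is at most $\ld^{-1/100}$.

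We say that $H(\rho)$ holds if there is a function $F_2^\rho$ on $[-\rho^2,0]\times\R^3$ such that, with $F_1^\rho=\ind_{B(L\rho)}(F-F_2^\rho)$,
\[
\|F_1^\rho\|_{L^2([-\rho^2,0];L^1)}\le\ld\rho^{3/2},\qquad\|F_2^\rho\|_{L^1([-\rho^2,0];\dot H^1)}\le\ld .
\]
This property is compatible with \eqref{scale}. By (c), it holds with $F_2^\rho=0$ for $R_0\le\rho\le LR_0$. The proposition therefore follows by downward induction from the next claim.

\smallskip
\noindent\textbf{Claim.} \emph{Let $\rho\le R_0/r$ be dyadic. If $H(\rho')$ holds for all dyadic $\rho'\in[\rho,\ld^{-2}\rho]$, then $H(r\rho)$ holds and $\rho^{1/2}|P_{\le1/\rho}v(0,0)|\le\ld^{1/2}$.}
\smallskip

We rescale so that $\rho=1$. Then (a) and (b) give
\begin{equation}\label{resc}
\|z\|_{L^\infty C^{3/4}}\le\ld^{40},\qquad\|\ell\|_{L^{10}([-2,2]\times B(L))}\le\ld .
\end{equation}

\textbf{Step 1: a bounded part and a part of small mass.}
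By the pigeonhole principle there is $t_0\in[-\frac34,-\frac12]$ such that
\[
\|F_1^1\|_{L^2([t_0-\tau,t_0];L^1)}\les\tau^{1/2}\ld .
\]
For $t\in J=[t_0,0]$, define
\[
\zeta=P_{\le K}\DD_{t_0-\tau}F_1^1(t_0),\qquad y(t)=S(t-t_0)(P_{\le K}v(t_0)-\zeta),\qquad w=v-y .
\]
By \eqref{StrL1}, $\|\zeta\|_{L^2}\les(K\tau)^{1/2}\ld=K^{-1}$. Hence
\begin{equation}\label{w0}
\|w(t_0)\|_{L^2}\les A\ld^{3/4},\qquad\|\nb y\|_{L^\infty L^2}+\|\nb w\|_{L^\infty L^2}\les A,\qquad(i\dt+\Delta)w=F .
\end{equation}
We show that
\begin{equation}\label{ybd}
|y|\lea Y\ \text{ on }J\times B(L/2),\qquad|\nb y|\lea KY\ \text{ on }J\times B(L/4).
\end{equation}
Since $y$ has frequencies $\les K$ and $\|y\|_{L^\infty}\les K^{1/2}A$, the second bound follows from the first by the rapid decay of the reproducing kernel. For the first, \eqref{Duh} gives
\[
y(t)=P_{\le K}\ell(t)-iP_{\le K}\int_{-\infty}^{t_0}S(t-t')\big(F-\ind_{[t_0-\tau,t_0]}F_1^1\big)(t')dt' .
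\]
Let $\rho_*$ be the largest dyadic number not exceeding $\ld^{-2}$. Split $[-\rho_*^2,t_0]$ into $J_1=[-1,t_0]$ and $J_\nu=[-\nu^2,-\nu^2/4]$, for dyadic $2\le\nu\le\rho_*$. On $J_\nu$, write $F=F_1^\nu+F_2^\nu+F_3^\nu$, where $F_3^\nu=\ind_{B(L\nu)^c}(F-F_2^\nu)$. The contributions to $|y|$ on $J\times B(L/2)$ are as follows.

\begin{itemize}
\item The function $P_{\le K}\ell$ is the convolution of $\ell$ with a Schwartz kernel at time scale $K^{-2}$ and length scale $K^{-1}$. By \eqref{resc} and $\|\ell\|_{L^{10}(\R\times\R^3)}\les A$, it is $\les K^{1/2}\ld+AK^{-100}\les Y$.
\item The times $t'\le-\rho_*^2$ contribute $\les A^5\rho_*^{-1/2}\les A^5\ld$, by Lemma \ref{Lem:disp}.
\item For $\nu\ge2$ and $t'\in J_\nu$ we have $t-t'\ge\nu^2/16$. By the dispersive estimate, $F_1^\nu$ contributes $\les\nu^{-3}\cdot\nu\cdot\ld\nu^{3/2}=\ld\nu^{-1/2}$.
\item The function $F_1^1$ occurs only for $t-t'\ge\tau$. It contributes $\les\ld(\int_\tau^\infty t^{-3}dt)^{1/2}\les\ld^{3/4}$.
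\item Each $F_2^\nu$ contributes $\les K^{1/2}\ld=Y$, by Bernstein's inequality. There are $O(\log\frac1\ld)$ values of $\nu$.
\item Each $F_3^\nu$ is bounded in $L^\infty L^{6/5}+L^1L^6$ by $CA^5$. It is supported at distance at least $L\nu/2\gg K\nu^2$ from $B(L/2)$. By \eqref{speed}, it contributes $O(\ld^{10})$.
\end{itemize}
This proves \eqref{ybd}.

\textbf{Step 2: the mass and Morawetz estimates.}
Let $\chi=\phi(8x/L)$, $g=\chi w$, and $b=y+z$. Then $u=w+b$ on $I\cap J$, and $|b|\lea Y$ on the support of $\chi$. The $L^6$ norms of $u,w,b$ and the $L^2$ norm of $\nb g$ are $O(A)$. We have
\[
(i\dt+\Delta)g=G:=\chi F+e,\qquad e=2\nb\chi\cdot\nb w+w\Delta\chi,\qquad\|e\|_{L^\infty L^2}\les A/L .
\]
Let $\ba$, $m$, and $\mathcal T$ be as in Lemma \ref{Lem:Mor}, and put $\MM=\int_J\|g\|_{L^4}^4dt$. Our goal is
\begin{equation}\label{goal}
m\lea\ld^{3/2},\qquad\MM\lea\ld^{9/4}.
\end{equation}

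Since $\im(\bar uF)=0$,
\[
|\im(\bar wF)|\le\min(|w|,|b|)\,|u|^5\les|b||w|^5+|b|^5|w| .
\]
H\"older's inequality gives
\begin{equation}\label{w5}
\int\chi^2|w|^5dx\le\|g\|_{L^4}^2\|w\|_{L^6}^3,\qquad\|\chi|b|^5\|_{L^2}\lea Y^2 .
\end{equation}
Thus $\mathcal T\lea Y\MM^{1/2}+m^{1/2}Y^2$. Also $m\le\|w(t_0)\|_{L^2}^2+2\mathcal T$. By \eqref{w0} and Young's inequality,
\begin{equation}\label{mass}
m+\mathcal T\lea\mu:=\ld^{3/2}+Y\MM^{1/2}.
\end{equation}

We next bound $\int\ba\cdot\{G,g\}\,dx$ from below. After an integration by parts, the contribution of $e$ is at most
\[
2m\|e\|_{L^2}\|\nb g\|_{L^2}+\|\dv\ba\|_{L^\infty}\|e\|_{L^2}\|g\|_{L^2}\lea m/L .
\]
We have $\{\chi F,\chi w\}=\chi^2\{F,w\}$. This vanishes for $t\notin I$. For $t\in I$,
\[
\{F,w\}=\{F,u\}-\{F,b\}=-\nb\Big(\frac23|u|^6-\re(F\bar b)\Big)-2\re(F\nb\bar y)-2\re(F\nb\bar z).
\]
We integrate the three terms against $\chi^2\ba$.

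In the first term we integrate by parts. The part containing $\nb(\chi^2)$ is $\lea m/L$. In the other part we use $\dv\ba\ge0$ and $\frac23|u|^6-|u|^5|b|\ge-C|b|^6$. Splitting the inner integral at $|x-x'|=Y^{-2}$, we obtain
\[
\int\chi^2|b|^6\dv\ba\,dx\le2m\sup_{x'}\int\frac{\chi^2|b|^6(x)}{|x-x'|}dx\lea mY^2 .
\]

By \eqref{ybd} and \eqref{w5}, the second term is bounded by
\[
Cm\int\chi^2(|w|^5+|b|^5)|\nb y|\,dx\lea m\big(KY\|g\|_{L^4}^2+Y^2\big).
\]

For the third term, let $\Psi=\chi^2\ba F$. We have $\|F\|_{L^1(B(L))}\lea L^{1/2}$ and the crude bound $m\lea L^2$. With Lemma \ref{Lem:disp} and the bounds on $\ba$, these give
\[
\|\Psi\|_{L^1}+\sup_{|h|\le1}|h|^{-1/2}\|\delta_h\Psi\|_{L^1}\lea L^{5/2}.
\]
By \eqref{resc}, $\|\nb P_Mz\|_{L^\infty}\les\ld^{40}M^{1/4}$. A Littlewood--Paley decomposition now yields
\[
\Big|\int\Psi\cdot\nb\bar z\,dx\Big|\lea\sum_{M\ge1}L^{5/2}M^{-1/2}\ld^{40}M^{1/4}\les\ld^{15}.
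\]

Combining these estimates with Lemma \ref{Lem:Mor} and \eqref{mass}, we arrive at
\begin{align*}
\MM&\lea\mu^{3/2}+\mu Y^2+\mu KY\MM^{1/2}+\ld^{15}\\
&\les\ld^{9/4}+\ld^{15/16}\MM^{3/4}+\ld^{11/8}\MM^{1/2}+\ld^{1/2}\MM .
\end{align*}
The quantity $\MM$ is finite. We absorb the last term and apply Young's inequality to get $\MM\lea\ld^{9/4}$. Then \eqref{mass} gives \eqref{goal}.

\textbf{Step 3: the next scale.}
On $[-r^2,0]\subset J$, set $F_2^r=\ind_I\NN(\chi y)$. Then $\|F_2^r\|_{L^1\dot H^1}\lea Y^4=\ld^{5/2}$. On $B(Lr)$ we have $\chi=1$, so
\[
|F-F_2^r|\les|g|^5+|g||y|^4+|z|(|y|^4+|z|^4).
\]
By \eqref{w5}, \eqref{ybd}, \eqref{resc}, and \eqref{goal},
\[
\|F_1^r\|_{L^2L^1}\lea\MM^{1/2}+m^{1/2}Y+\ld^{40}L\lea\ld^{9/8}.
\]
Since $\ld r^{3/2}\sim\ld^{17/16}$, this proves $H(r)$. Finally, $v=y+g$ on $B(L/8)$, so
\[
|P_{\le1}v(0,0)|\lea Y+m^{1/2}+L^{-1}\lea\ld^{5/8}.
\]
The claim follows.
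\end{proof}

\subsection{The set of irregular points}\label{SUB:set}
Fix the constants
\[
\gamma=10^{-3},\qquad p=12/\gamma,\qquad\theta=1-\frac3p,\qquad\frac1q=\frac12-\frac1p .
\]
Below, all exponents $C$ are absolute and independent of a further small constant $\eps>0$. We choose $\eps$ so that $C\eps\le\alpha/10$ for each of the finitely many exponents $C$ that occur, including $C=1$. We put $s_0=1-\eps/2$ and fix $s_0<\sigma<\min(s,1)$.

Fix $\omega$ for which \eqref{zN} and Proposition \ref{Prop:beam} hold, and write $u_0=f^\omega$. Let $N\le n$ be dyadic, and let $u$ be the smooth global solution with data $P_{\le n}u_0$ (see Lemma \ref{Lem:CKSTT} below). Set
\[
z=\sum_{N<M\le n}z_M,\qquad v=u-z,\qquad\ell=S(t)P_{\le N}u_0,\qquad A=N^\eps,\qquad R=R_N .
\]
In this subsection and the next, we assume that
\begin{equation}\label{boot}
\|v\|_{L^\infty([0,T];H^1)}\le A
\end{equation}
and that $N$ is large. The lower bound on $N$ and the implicit constants may depend on $\omega$ and $\sigma$, but not on $n$ or $T$.

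By \eqref{zN} and interpolation,
\begin{equation}\label{zsmall}
\sup_t\big(\|z\|_{C^{3/4}}+\|z\|_{L^6}+[z]\big)\le N^{-1/8},\qquad\|\ell\|_{L^\infty_{t,x}}\les1 .
\end{equation}
In particular, \eqref{hypA} holds. Since $H^1\subset B^\theta_{q,2}$ and $\sigma>1-\frac1p$, we also have on $[0,T]$
\begin{equation}\label{ubd}
\|u\|_{H^{1-2/p}}+\|u\|_{L^6}+[u]+\|u\|_{B^\theta_{q,2}}\les A .
\end{equation}

\begin{lemma}\label{Lem:cubes}
Let $N^{-\gamma}\le\ld\le A^{-C_0}$. There is a union $\BB_\ld$ of at most $\ld^{-340}$ unit cubes such that every point of $([0,T]\times\R^3)\setminus\BB_\ld$ is $(\ld,1)$-regular, and
\begin{equation}\label{L6small}
\big\|\ind_{\BB_\ld^c}(|u|+|v|)\big\|_{L^\infty([0,T];L^6)}\les(\ld A)^{1/3}.
\end{equation}
Moreover, for every $Y\in\ZZ_N$, on $[0,T]$,
\begin{equation}\label{gain}
\||u|^3Y\|_{L^2L^2}+\||u|^4Y\|_{L^2L^{6/5}}\les A^4N^{-\gamma}\|Y\|_{\ZZ_N}.
\end{equation}
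\end{lemma}

\begin{proof}
Apply Proposition \ref{Prop:reg} with $t_{\rm in}=0$ and $R_0\sim\ld^{-44}$, so that $\RR\sim\ld^{-64}$. Condition (a) follows from \eqref{zsmall}, because $120\gamma<\frac18$. The left side of (c) is $\les\RR A^5\ll\ld R_0^{3/2}$.

Since $\|\ell\|_{L^{10}(\R\times\R^3)}\les A$, a maximal disjoint family of cylinders $Q_*$ violating (b) has $O((A/\ld)^{10})$ members. Hence the points where (b) fails are covered by $O((A/\ld)^{10}\RR^5)\le\ld^{-340}$ unit cubes.

Outside these cubes, \eqref{Hed} gives $|v|\les\min(|v|,\ld^{1/2})+v_\ld$. Since $\|\min(|v|,\ld^{1/2})\|_{L^6}^6\le\ld^2A^2$, this and \eqref{zsmall} prove \eqref{L6small}.

For \eqref{gain}, take $\ld=N^{-\gamma}$. Outside $\BB_\ld$, use \eqref{L6small} and the $L^2L^\infty$ and $L^2L^6$ norms of $Y$. Each cube of $\BB_\ld$ contributes $\les A^4N^{-1/2}\|Y\|_{\ZZ_N}$, and $\ld^{-340}N^{-1/2}\le N^{-\gamma}$.
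\end{proof}

The cubes of $\BB_\ld$ may lie far apart. The next lemma shows that concentration at small scales takes place in a single bounded region, where it occupies a thin set. Let $\ld_0=A^{-C_0}$.

\begin{lemma}\label{Lem:core}
There are $T_1,D\in[1,A^C]$ such that the following statements hold with $T'=\min(T,T_1)$.
\begin{enumerate}
\item[(i)] If $T>T_1$, then $\|u\|_{L^2([T_1,T];L^p)}\les A$.
\item[(ii)] Every point $(t,x)$ with $0\le t\le T'$ and $|x|\ge D$ is $(\ld_0,R)$-regular.
\item[(iii)] If $J\subset[0,T]$ is an interval of length at most $R^2$, there are $A^C$ balls of radius $R$ such that $(t,x)$ is $(\ld_0,R)$-regular whenever $t\in J$ and $x$ lies outside these balls.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ld=\ld_0$, and let $c_0$ be a small absolute constant. By dominated convergence there is $D_0\ge1$, depending only on $u_0$, such that $\chi_0=1-\phi(x/D_0)$ satisfies
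\begin{equation}\label{tail}
\sum_{M\ge1}\Big(\|\chi_0z_M\|_{X^{1/2}(\R)}+\|z_M\|_{X^{1/2}([D_0,\infty))}\Big)\le c_0 .
\end{equation}
We may assume $A\ge D_0$.

(i) Choose $T_1\in[D_0+\ld^{-4},A^C]$ so that $\BB_\ld$ does not meet the slab $[T_1-\ld^{-4},T_1]\times\R^3$. Suppose $T>T_1$, and put
\[
h=v(T_1)-\ell(T_1)=\DD_0\NN(u)(T_1),\qquad\|h\|_{H^1}\le2A .
\]
Apply Lemma \ref{Lem:disp}, using \eqref{L6small} on the slab and \eqref{ubd} at earlier times. For $t\ge0$ and $M\ge1$, we obtain
\[
\|S(t)P_Mh\|_{L^\infty}\les M^{1/2}(\ld A)^{4/3}A+\ld A^5\les M^{1/2}\ld A^5 .
\]
The Strichartz and Bernstein inequalities give $\|S(t)P_Mh\|_{L^{20}L^{5/2}}\les M^{1/5}\|P_Mh\|_{L^2}$. Interpolating between these bounds yields
\[
M^{3/20}\|S(t)P_Mh\|_{L^{40}(\R_+;L^5)}\les(\ld A^5)^{1/2}(M\|P_Mh\|_{L^2})^{1/2}.
\]
Summing fifth powers, we get $\|S(t)h\|_{X(\R_+)}\les\ld^{1/2}A^3\le c_0$.

Together with \eqref{tail}, this shows that $S(t-T_1)u(T_1)$ is $O(c_0)$ in $X([T_1,\infty))$. By \eqref{nonX} and a continuity argument, $\|u\|_{X([T_1,T])}\les c_0$. Then \eqref{Str} and \eqref{nonS} give $\|u\|_{\Ss^{1/2}([T_1,T])}\les A$. Since $W^{1/2,6}\subset L^p$, this proves (i).

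(ii) By \eqref{tail} and \eqref{nonX}, Picard iteration produces a solution of
\[
U=\chi_0\ell+\DD_0\NN(U),\qquad\|U\|_{X^{1/2}(\R_+)}\le2c_0 .
\]
Applying \eqref{Str} and \eqref{nonS} to the iterates shows that $\|U\|_{\Ss^1(\R_+)}\les A$. In the region $|x|>2D_0$, the function $U$ solves \eqref{NLS} and $U(0)=v(0)$.

Let $W=\ld^{-131}T_1$. Choose $D_1\in[3D_0,A^C]$ so that $\BB_\ld$ does not meet the shell $\{D_1\le|x|\le D\}$, where $D=D_1+W+1$. Let $\chi_1$ be a smooth cutoff that vanishes for $|x|\le D_1$, equals one for $|x|\ge D-1$, and varies on the scale $W$. Then $d=\chi_1(v-U)$ satisfies $d(0)=0$ and
\begin{equation}\label{eqd}
(i\dt+\Delta)d=\chi_1(\NN(v)-\NN(U))+\chi_1(\NN(u)-\NN(v))+[\Delta,\chi_1](v-U).
\end{equation}
Suppose that, for some $t_1\le T'$,
\begin{equation}\label{bootd}
\|d\|_{L^\infty([0,t_1];L^2)}\le\ld^{130}.
\end{equation}

We apply Proposition \ref{Prop:reg} at a point with $t_*\in[0,t_1]$ and $|x_*|\ge D$. Take $t_{\rm in}=0$ and $R_0\sim\ld^{40}$, so that $\RR\sim\ld^{20}$. Conditions (a) and (b) follow from \eqref{zsmall}; the left side of (b) is $\les\RR^{1/2}$. On $Q_*$ we have $u=U+d+z$. We use $U\in L^{40}L^{30}$, $|z|\le1$, and $\|d\|_{L^5}^5\le\|d\|_{L^2}^{1/2}\|d\|_{L^6}^{9/2}$. The left side of (c) is then
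\[
\les\RR^{13/4}+\ld^{65}A^{9/2}+\RR^4\ll\ld^{61}\sim\ld R_0^{3/2}.
\]
Hence all such points are $(\ld,R_0)$-regular.

By \eqref{Hed}, for $t\le t_1$ and $|x|\ge D$ we have both $|v|\les\ld^{-20}+v_\ld$ and $|v|\le|U|+|d|$. Therefore
\[
|v|\les|U|+v_\ld+\min(\ld^{-20},|d|).
\]
By \eqref{bootd}, the last term has $L^6$ norm at most $\ld^{30}$. On the shell we use \eqref{L6small}. It follows that
\[
|\chi_1(\NN(v)-\NN(U))|\les(|U|^4+V^4)|d|,\qquad\|V\|_{L^\infty L^6}\les(\ld A)^{1/3}.
\]
Now \eqref{Str}, \eqref{nonS}, and \eqref{eqd} give, on $[0,t_1]$,
\[
\|d\|_\Ss\les\big(c_0^4+(\ld A)^{4/3}\big)\|d\|_\Ss+T_1^{1/2}A^4N^{-1/8}+T_1A/W .
\]
Thus $\|d\|_\Ss\le\frac12\ld^{130}$. By continuity, \eqref{bootd} holds with $t_1=T'$. Since $R\le R_0$, this proves (ii).

(iii) Apply Proposition \ref{Prop:reg} with $I=J$ and $R_0\sim\ld^{-12}R$. The free solution in (b) now starts from the left endpoint of $J$. Since $\RR\sim\ld^{-32}R\le1$, condition (a) holds. The left side of (c) is $\les R\RR^{1/2}A^5\ll\ld R_0^{3/2}$. The free solution has $L^{10}(\R\times\R^3)$ norm $O(A)$. So (b) can fail only for $x_*$ in $O((A/\ld)^{10})$ balls of radius $2\RR$. Each of these is covered by $A^C$ balls of radius $R$.
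\end{proof}

\subsection{An estimate away from the irregular set}
Let $\Sigma_0$ be the set of points in $[0,T']\times\R^3$ that are not $(\ld_0,R)$-regular. Let $\Sigma$ be its neighborhood of width $2R^2$ in time and $2R$ in space. By Lemma \ref{Lem:core}, $\Sigma$ satisfies the hypotheses of Proposition \ref{Prop:beam} with $m$ and $D$ at most $A^C$.

Mollifying an indicator function, we obtain a smooth function $0\le\chi\le1$ that vanishes on $\Sigma_0$, equals one outside $\Sigma$, and satisfies
\[
R|\nb\chi|+R^2|\nb^2\chi|+R^2|\dt\chi|\les1 .
\]
For $t>T'$ we redefine $\chi=1$. With $x_1=x$ and $x_2=x+h$, we have
\begin{equation}\label{diff}
|\delta_h(\chi\NN(u))(x)|\les\sum_{i=1}^2\Big(\ind_{t\le T'}\frac{|h|}R|u(x_i)|^5+\chi(x_i)|u(x_i)|^4|\delta_hu(x)|\Big).
\end{equation}
To see this, let the smaller of $\chi(x_1)$ and $\chi(x_2)$ multiply $\delta_h\NN(u)$.

\begin{proposition}\label{Prop:ext}
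We have $\|\chi u\|_{L^2([0,T];L^p)}\les A^CR^{-2}$.
\end{proposition}

\begin{proof}
By Lemma \ref{Lem:core}\,(i), it suffices to work on $[0,T']$. The function $g=\chi u$ satisfies
\[
(i\dt+\Delta)g=\chi\NN(u)+e,\qquad e=2\nb\chi\cdot\nb u+(\Delta\chi+i\dt\chi)u .
\]
By \eqref{ubd}, $\|g\|_{H^{1-2/p}}+\|e\|_{H^{-2/p}}\les AR^{-2}$.

As in \cite{BGT04}, we estimate $P_Mg$ on $O(MT_1)$ time intervals of length at most $M^{-1}$. On each of them we apply \eqref{Str}, \eqref{StrL1}, and Bernstein's inequality from $L^6$ to $L^p$. Summing the squares gives
\[
\|P_Mg\|_{L^2L^p}\les M^\theta\Big(T_1^{1/2}\|P_Mg\|_{L^\infty L^2}+M^{-1}\|P_Me\|_{L^2L^2}+\|P_M(\chi\NN(u))\|_{L^2L^1}\Big).
\]
The first two terms are $\les A^CR^{-2}M^{-1/p}$. By the Littlewood--Paley inequality,
\begin{equation}\label{ext1}
\|g\|_{L^2L^p}\les A^CR^{-2}+\|\chi\NN(u)\|_{L^2B^\theta_{1,2}}.
\end{equation}

Where $\chi\ne0$, \eqref{Hed} gives $|u|\les R^{-1/2}+u_*$ with $u_*=v_{\ld_0}+|z|$. Hence
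\[
\chi|u|^4\les R^{-3/2}|u|+|g|u_*^3,\qquad\|u_*^3\|_{L^\infty L^2}\les\ld_0A .
\]
By \eqref{diff}, H\"older's inequality, and \eqref{ubd}, at each time
\[
\|\delta_h(\chi\NN(u))\|_{L^1}\les R^{-1}A^5|h|+R^{-3/2}A\|\delta_hu\|_{L^2}+\ld_0A\|g\|_{L^p}\|\delta_hu\|_{L^q}.
\]
Take the norm in $L^2(\{|h|\le1\},|h|^{-3-2\theta}dh)$ and use \eqref{ubd} again. Since $\|\NN(u)\|_{L^1}\les A^5$, we obtain
\[
\|\chi\NN(u)\|_{B^\theta_{1,2}}\les A^5R^{-3/2}+\ld_0A^2\|g\|_{L^p}.
\]
The norm $\|g\|_{L^2L^p}$ is finite because $u$ is smooth, and $\ld_0A^2\ll1$. The last term is therefore absorbed in \eqref{ext1}.
\end{proof}

\subsection{Perturbation lemma}
We recall the deterministic global theory \cite[Theorem 1.1 and Lemma 3.12]{CKSTT08}.

\begin{lemma}\label{Lem:CKSTT}
For data $h\in H^\infty(\R^3)$, equation \eqref{NLS} has a global solution $u\in C(\R;H^\infty)$. Its mass and energy are conserved, and $\|u\|_{\Ss^1(\R)}\le C(\|h\|_{H^1})$.
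\end{lemma}

The following lemma is a version, in the space $X$, of the standard perturbation argument; compare \cite{TVZ07,BOP15,LOT24}.

\begin{lemma}\label{Lem:per}
For every $B>0$ there are $\eta(B)>0$ and $C(B)$ with the following property. Let $u=v+z$ be a smooth solution of \eqref{NLS} on an interval $J$ with left endpoint $t_0$, where $z$ is a smooth free solution. If $\|v(t_0)\|_{H^1}\le B$ and $\|z\|_{X(J)}\le\eta(B)$, then $\|u\|_{X(J)}\le C(B)$.
\end{lemma}

\begin{proof}
Let $\tilde u$ solve \eqref{NLS} with $\tilde u(t_0)=v(t_0)$. By Lemma \ref{Lem:CKSTT}, we can split $J$ into consecutive intervals $J_1,\dots,J_{j_0}$, with $j_0=j_0(B)$, on which $\|\tilde u\|_{X(J_j)}\le c$. Here $c$ is a small absolute constant. We have
\[
u-\tilde u=z+\DD_{t_0}(\NN(u)-\NN(\tilde u)).
\]
By \eqref{nonX}, the numbers $a_j=\|u-\tilde u\|_{X(J_j)}$ satisfy
\[
a_j\le\eta+C\sum_{i\le j}(c+a_i)^4a_i .
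\]
The same holds with $J_j$ replaced by an initial subinterval. If $2^{j_0+1}\eta\le c$, induction and continuity give $a_j\le2^j\eta$ for all $j$.
\end{proof}

\section{Proof of global well-posedness and scattering}\label{SEC:Th}

We keep $\omega$, $u_0$, and the parameters of Subsection \ref{SUB:set}. Let $u_n$ be the smooth solution with data $P_{\le n}u_0$, and put
\[
w_n=u_n-S(t)P_{\le n}u_0=\DD_0\NN(u_n).
\]
We first estimate the energy exchanged with a single dyadic block.

\begin{proposition}\label{Prop:exch}
Let $N\le n$ with $N$ large, and assume \eqref{boot} for $u=u_n$. Then
\[
|\langle w_n(T),\Delta z_N(T)\rangle|\le N^{-\alpha/2}.
\]
\end{proposition}

\begin{proof}
Let $\Sigma$ and $\chi$ be as before Proposition \ref{Prop:ext}. Use Proposition \ref{Prop:beam} to write $N^{-2}\Delta z_N=Z^\sharp+Z^\flat$. Since $w_n=v-\ell$, we have $\|w_n(T)\|_{H^1}\le2A$. Hence \eqref{beam} gives
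\begin{equation}\label{ex1}
|\langle w_n(T),Z^\sharp(T)\rangle|\les A^CRN^{-1-\sigma}.
\end{equation}
Because $Z^\flat$ is a free solution,
\[
\langle w_n(T),Z^\flat(T)\rangle=-i\int_0^T\langle(1-\chi)\NN(u),Z^\flat\rangle\,dt-i\int_0^T\langle\chi\NN(u),Z^\flat\rangle\,dt .
\]
The first integrand is supported in $\Sigma$. By \eqref{beam} and \eqref{ubd}, the first integral is $\les A^CN^{-10}$.

For the second integral, let $k_N$ be the kernel of a smooth real radial multiplier that equals one on $\{N/4\le|\xi|\le4N\}$ and vanishes near the origin, obtained by dilating a fixed multiplier. Then $\int k_N=0$, and
\[
\langle\chi\NN(u),Z^\flat\rangle=\int k_N(h)\langle\delta_h(\chi\NN(u)),Z^\flat\rangle\,dh .
\]
By \eqref{diff} and H\"older's inequality,
\begin{align*}
&\int_0^T|\langle\delta_h(\chi\NN(u)),Z^\flat\rangle|\,dt\\
&\qquad\les\Big(\frac{|h|}RT_1^{1/2}\|u\|_{L^\infty L^4}^2+\|\chi u\|_{L^2L^p}\|\delta_hu\|_{L^\infty L^q}\Big)
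\sup_{h'\in\R^3}\big\||u|^3Z^\flat(\cdot+h')\big\|_{L^2L^2}.
\end{align*}
By \eqref{ubd} and Proposition \ref{Prop:ext}, the first factor is $\les A^CR^{-2}(|h|+|h|^\theta)$. By \eqref{gain} and \eqref{beam}, the second factor is $\les A^4R^{-21}N^{-\gamma-\sigma}$. Integrating against $|k_N|$, we find
\begin{equation}\label{ex2}
|\langle w_n(T),Z^\flat(T)\rangle|\les A^CR^{-23}N^{-\theta-\gamma-\sigma}\les A^CN^{-1-\sigma-\gamma/2},
\end{equation}
since $1-\theta=\gamma/4$ and $23\alpha\le\gamma/4$. From \eqref{ex1} and \eqref{ex2},
\[
|\langle w_n(T),\Delta z_N(T)\rangle|\les A^CN^{1-\sigma-\alpha}.
\]
The result follows because $A^C\le N^{\alpha/10}$ and $1-\sigma<\alpha/20$.
\end{proof}

\begin{proposition}\label{Prop:energy}
There is a dyadic number $N_0=N_0(\omega)$ such that, for all $n>N_0$,
\[
\|w_n\|_{L^\infty(\R_+;H^1)}\le\tfrac12N_0^\eps .
\]
Moreover, \eqref{boot} holds for all $N_0\le N\le n$ and all $T>0$.
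\end{proposition}

\begin{proof}
Suppose that $\|w_n\|_{L^\infty([0,T];H^1)}\le\frac12N_0^\eps$. By \eqref{zN},
\[
\|P_{\le N}u_0\|_{H^1}\les N^{1-\sigma}\le N^{\eps/2}.
\]
If $N_0$ is large, then \eqref{boot} holds for every $N\in[N_0,n]$, and Proposition \ref{Prop:exch} applies to each such $N$.

Let $z$, $v$, and $\ell$ correspond to $N=N_0$, so that $v=\ell+w_n$. We have
\[
E(u_n)=\tfrac12\|\nb v\|_{L^2}^2+\tfrac16\|u_n\|_{L^6}^6-\re\langle w_n,\Delta z\rangle+\Big(\re\langle\nb\ell,\nb z\rangle+\tfrac12\|\nb z\|_{L^2}^2\Big).
\]
Both $E(u_n)$ and the expression in parentheses are independent of time. By \eqref{zN}, the norms $\|P_{\le n}u_0\|_{L^6}$ are bounded. Therefore
\[
\|\nb v(T)\|_{L^2}^2\les\|\nb P_{\le N_0}u_0\|_{L^2}^2+1+\sum_{N>N_0}N^{-\alpha/2}\les N_0^\eps .
\]
Conservation of mass gives $\|w_n(T)\|_{L^2}\les1$. Hence $\|w_n(T)\|_{H^1}\les N_0^{\eps/2}$, which is at most $\frac14N_0^\eps$ for large $N_0$. Since $w_n(0)=0$ and $w_n$ is continuous in $H^1$, a continuity argument completes the proof.
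\end{proof}

\begin{proof}[Proof of Theorem \ref{Th}]
By time reversal it suffices to treat $t\ge0$; note that $\overline{f^\omega}$ is again of the form \eqref{rand}. For $n>N_0$, write $u_n=v_n+z^n$ with $z^n=\sum_{N_0<N\le n}z_N$. All bounds below are uniform in $n$.

\textbf{Uniform space-time bounds.}
Proposition \ref{Prop:energy} gives $\|v_n\|_{L^\infty(\R_+;H^1)}\le B:=N_0^\eps$. Also $\|z^n\|_{X(\R_+)}\les1$. We split $\R_+$ into a bounded number of intervals on which $\|z^n\|_X\le\eta(B)$, and apply Lemma \ref{Lem:per} on each of them. This gives
\begin{equation}\label{Xbd}
\|u_n\|_{X(\R_+)}\les1 .
\end{equation}
Next,
\[
|\nb\NN(u_n)|\les|u_n|^4|\nb v_n|+|u_n|^4|\nb z^n| .
\]
We apply \eqref{gain} for each $N\in(N_0,n]$ and use \eqref{zN}:
\[
\||u_n|^4\nb z^n\|_{L^2(\R_+;L^{6/5})}\les\sum_{N>N_0}N^{4\eps-\gamma+1-\sigma}\les1 .
\]
By \eqref{Xbd}, we can split $\R_+$ into a bounded number of intervals on which $\|u_n\|_X$ is small. On each of them, \eqref{Str} and \eqref{nonS} bound $\|\nb v_n\|_\Ss$. Consequently,
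\begin{equation}\label{Nbd}
\|\nb\NN(u_n)\|_{L^{20/11}L^{5/4}+L^2L^{6/5}}\les1\quad\text{on }\R_+ .
\end{equation}

\textbf{Existence and scattering.}
The same subdivision argument, with \eqref{Xbd} and \eqref{nonS}, gives
\[
\|u_n-u_{n'}\|_{\Ss(\R_+)}+\|\NN(u_n)-\NN(u_{n'})\|_{L^{20/11}L^{5/4}}\les\|(P_{\le n}-P_{\le n'})u_0\|_{L^2}.
\]
Thus $u_n$ converges in $\Ss(\R_+)$ to a function $u$, and $\NN(u_n)\to\NN(u)$ in $L^{20/11}L^{5/4}$. In particular, $u$ solves \eqref{NLS} with data $u_0$.

The space in \eqref{Nbd} is reflexive, so $\nb\NN(u)$ belongs to it. By \eqref{Str},
\[
u-S(t)u_0=\DD_0\NN(u)\in C(\R_+;H^1).
\]
The same estimate on $[t,t']$, with $t,t'\to\infty$, shows that $S(-t)\DD_0\NN(u)(t)$ has a limit $w_+$ in $H^1$. This is the asserted scattering.

\textbf{Uniqueness.}
By \eqref{zN}, $S(t)u_0\in C(\R;L^2\cap L^6)$. Hence any two solutions $u,u'$ in the class of Theorem \ref{Th} belong to $C(\R;L^2\cap L^6)$. On a compact time interval their trajectories are compact in $L^6$. So we can write $|u|^4+|u'|^4=V_1+V_2$, where $V_1$ is as small as we wish in $L^\infty L^{3/2}$ and $V_2$ is bounded. If $u=u'$ at the left endpoint of a subinterval $J$, then \eqref{Str} gives
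\[
\|u-u'\|_{\Ss(J)}\les\big(\|V_1\|_{L^\infty L^{3/2}}+|J|\|V_2\|_{L^\infty_{t,x}}\big)\|u-u'\|_{\Ss(J)}.
\]
Thus $u=u'$ on $J$ when $|J|$ is small, and iteration gives $u=u'$ everywhere.
\end{proof}

\end{document}
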